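\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Universality up to the Thouless energy]{Universality in Total Variation up to the Thouless Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an $N\times N$ real symmetric or complex Hermitian random band matrix with band width $W\gg\sqrt N$ and smoothly distributed entries. We prove that the joint law of any $k\le N^{-\eps}W^2/N$ consecutive bulk eigenvalue gaps of $H$ agrees with that of the GOE or GUE up to $N^{-c}$ in total variation. Up to the factor $N^{-\eps}$, this is the entire Thouless window, in which Altshuler and Shklovskii predicted Wigner--Dyson statistics. The proof uses the local law and quantum unique ergodicity to steer a Dyson Brownian motion onto the spectrum of $H$ at vanishing entropy cost. The same argument gives universality in total variation for $N^{1-\eps}$ eigenvalues at the hard edge of sample covariance matrices with a flat, doubly stochastic variance profile.
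\end{abstract}

\maketitle

\section{Introduction}

Let $H=(H_{ab})$ be a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix indexed by the discrete circle $\Z_N$, with periodic distance $|a-b|$. We fix an integer band width $W\le N/10$ and one of the following two variance profiles.
\begin{itemize}
\item[(a)] $S_{ab}=Z^{-1}\varphi(|a-b|/W)$, where $\varphi\ge0$ is smooth, even and supported in $[-1,1]$, $\varphi(0)>0$, and $Z$ is chosen so that $\sum_bS_{ab}=1$.
\item[(b)] $\Z_N$ is cut into blocks of length $W$, and $S_{ab}=1/(3W)$ if $a,b$ lie in equal or adjacent blocks, $S_{ab}=0$ otherwise.
\end{itemize}
For $a\le b$ we put $H_{ab}=\sqrt{S_{ab}}\,\zeta_{ab}$, except that $H_{ab}=\sqrt{S_{ab}/2}\,(\zeta_{ab}+\ii\zeta'_{ab})$ if $\beta=2$ and $a<b$. The variables $\zeta_{ab},\zeta'_{ab}$ are real and i.i.d., with mean zero and variance one. We assume that they have a smooth density $p>0$ with
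\begin{equation}\label{e:smooth}
\int_\R\Big(|u|^q+\Big|\frac{p^{(m)}(u)}{p(u)}\Big|^q\Big)p(u)\,du<\infty\qquad\text{for all }m,q\ge1 .
\end{equation}
The Gaussian density is an example. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$. Let $\mu_1\le\dots\le\mu_N$ be those of the GOE ($\beta=1$) or GUE ($\beta=2$), normalized so that both spectra follow the semicircle law $\rho_{sc}(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$.

Local laws and delocalization bounds are proved largely with universality in mind. Cacciapuoti, Maltsev and Schlein \cite{CMS}, for example, obtain both up to the hard edge of sample covariance matrices. They point out that universality there, first proved in \cite{TV}, can then be derived by adding a small Gaussian component. Two questions lie behind this program. Does universality survive beyond mean-field models? And how large a piece of the spectrum is universal?

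\bigskip

For band matrices, physics answers both questions. Wigner--Dyson statistics are expected when the Thouless conductance
\[
g=W^2/N
\]
is large \cite{FM}. According to Altshuler and Shklovskii \cite{AS}, they should then govern every window shorter than the Thouless energy $(W/N)^2$, that is, any $k\ll g$ consecutive eigenvalues. For $k\gg g$ the number variance should grow like $(k/g)^{1/2}$ instead of $\log k$.

The first prediction is now a theorem. After \cite{BYY,SS} and much other work, Yau and Yin \cite{YY} proved delocalization and universality for $W\ge N^{1/2+\eps}$ in the complex Gaussian block model. Erd\H os and Riabov \cite{ER} treated general profiles and entries in both symmetry classes, and obtained the optimal rate in quantum unique ergodicity. For the localized and critical regimes see \cite{FZ,GR}. The universality statements in \cite{YY,ER} concern correlation functions of fixed order on the scale of one spacing. On mesoscopic scales, Erd\H os and Knowles \cite{EK} proved the Altshuler--Shklovskii formulas for smooth linear statistics in windows much longer than $W^{-1/3}$.

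\bigskip

Our main result establishes the Wigner--Dyson regime of \cite{AS} for all statistics of the gaps at once.

\begin{theorem}\label{t:band}
Let $H$ be a band matrix as above and fix $\eps,\kappa>0$. There exists $c=c(\eps)>0$ such that, for $N$ large enough, $\kappa N\le j\le(1-\kappa)N$ and
\[
1\le k\le N^{-\eps}\,\frac{W^2}{N},
\]
we have
\begin{equation}\label{e:main}
\TV\Big((\lambda_{j+i}-\lambda_j)_{i=1}^k\,,\ (\mu_{j+i}-\mu_j)_{i=1}^k\Big)\le N^{-c}.
\end{equation}
\end{theorem}

The proof is completed in Section \ref{s:tv}. An equivalent statement is that $H$ can be coupled with a Gaussian matrix so that, with probability at least $1-N^{-c}$, all $k$ gaps are exactly equal. There is no average over the label $j$ and no regularity condition on the observable. For instance, the smallest gap in the window, the largest gap, and $\lambda_{j+k}-\lambda_j$ have the same asymptotic laws as for the Gaussian ensemble, under any normalization. Universality of finitely many gaps with fixed labels is known for mean-field ensembles in the weak sense \cite{EY}. For band matrices we know of no earlier result in total variation, even for $k=1$.

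The prediction of \cite{AS} indicates that \eqref{e:main} fails for $k\ge N^\eps g$. We do not prove this converse. Some continuity of the entries is necessary for \eqref{e:main}, although \eqref{e:smooth} is surely more than is needed.

The method also applies in the setting of \cite{CMS}. There the conductance is of order $N$, and the hard edge fixes the positions of the eigenvalues as well as their gaps. We call a profile flat if all variances are comparable to $1/N$.

\begin{theorem}\label{t:hard}
Let $S$ be a doubly stochastic $N\times N$ matrix with $\kappa\le NS_{ab}\le\kappa^{-1}$. Let $X$ have independent entries $\sqrt{S_{ab}}\,\zeta_{ab}$ if $\beta=1$, or $\sqrt{S_{ab}/2}\,(\zeta_{ab}+\ii\zeta'_{ab})$ if $\beta=2$, with $\zeta,\zeta'$ as above. For every $\eps>0$ there exists $c>0$ such that the following holds for $N$ large enough. The joint law of the $\lfloor N^{1-\eps}\rfloor$ smallest eigenvalues of $X^*X$ is within $N^{-c}$, in total variation, of the corresponding law for i.i.d.\ Gaussian entries of variance $1/N$.
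\end{theorem}

This theorem is proved in Section \ref{s:hard}.

\bigskip

We now describe the proof of Theorem \ref{t:band}. We let $H$ evolve by an Ornstein--Uhlenbeck flow with its own band profile. By quantum unique ergodicity, the eigenvalues follow Dyson's equation up to relative errors of order $1/g$ in the coefficients. We drive a stationary Dyson Brownian motion with almost the same noise. After a time somewhat shorter than the Thouless energy, the two configurations locally differ by a translation, plus an error much smaller than the spacing. We then add a drift that pulls the Gaussian eigenvalues onto those of $H$. This is done in logarithmically many stages of geometrically decreasing length, each of which has small relative entropy. The remaining discrepancy is an arbitrarily large negative power of $N$, and this suffices for total variation.

Several ingredients come from earlier work. Coupling Dyson Brownian motions through their noise is due to \cite{BEYY}. Flows with perturbed coefficients or weakly correlated noises appear in \cite{CL,CES}. The observable in Lemma \ref{l:relax} is a relative of the one in \cite{B}. Steering by a change of measure is a known device in stochastic analysis \cite{ATW,HMS}. The reverse heat flow is from \cite{EPRSY}, and the last step follows the principle of \cite{BC}. The deep input on band matrices is the work \cite{ER}, quoted in Proposition \ref{p:input}.

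\section{Basic definitions and results}

\subsection{Scales and notation}
In Theorem \ref{t:band} we may assume that $g\ge N^\eps$. We set
\begin{equation}\label{e:scales}
L=\lfloor N^{-\eps/2}g\rfloor,\qquad \delta=N^{-\eps/100},\qquad T=\delta^2L,\qquad K=\delta^4L,\qquad T'=\delta^5L .
\end{equation}
Then $L\ge\delta^{-50}/2$, $L/N\le\delta^{50}$, $L\le g\le W$ and $k+1\le K$. We write $I=\{-L,\dots,L\}$ and $\sigma^2=2/\beta$.

Let $\xi=N^{\eps'}$, where $\eps'$ is a sufficiently small multiple of $\eps$. \emph{We write $A\lesssim B$ if $A\le C\xi^{C_1}B$, where $C_1$ is an absolute constant and $C$ does not depend on $N$.} In particular $\log N\lesssim1$. Since $\eps'$ is chosen last, $A\lesssim\delta^{1/2}$ implies $A\le\delta^{1/4}$ for large $N$. As usual, $A\prec B$ means that $\PP(|A|>N^{\epsilon}B)\le N^{-1/\epsilon}$ for every fixed $\epsilon>0$ and large $N$.

Define $E_j$ by $\int_{-2}^{E_j}\rho_{sc}=j/N$, and put $\rho=\rho_{sc}(E_j)$. We measure energies in units of the mean spacing $1/(N\rho)$. In these units the density, the classical locations and the mean force exerted from outside the window are given by
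\[
\varrho(u)=\frac1\rho\,\rho_{sc}\Big(E_j+\frac u{N\rho}\Big),\qquad \int_0^{\gamma_i}\varrho=i,\qquad F(u)=\mathrm{p.v.}\!\int_{\gamma_{-L}}^{\gamma_L}\frac{\varrho(v)}{v-u}\,dv .
\]
We have $\varrho(u)=1+O(L/N)$ for $|u|\le 10L$, and
\begin{equation}\label{e:F}
|F(u)|\le C(\delta+|u|/L),\qquad|F'(u)|\le C/L\qquad\text{for }|u|\le 2L/3 .
\end{equation}
We fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. We put
\[
\chi_L(u)=\chi(u/L),\qquad\omega_R(u)=(1+u^2/R^2)^{-1}.
\]
Divided differences of a function $\psi$ are denoted by $\psi[u,v]$ and $\psi[u,u,v]=\partial_u\psi[u,v]$.

\subsection{Local law and quantum unique ergodicity}
Let $G(z)=(H-z)^{-1}$ and $m_N=N^{-1}\Tr G$, and let $m$ be the Stieltjes transform of $\rho_{sc}$. For orthonormal eigenvectors $u_i$ of $H$ we put
\[
U_{il}(a)=\overline{u_i(a)}\,u_l(a)-N^{-1}\one_{i=l}.
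\]
By the bulk we mean $[-2+\kappa',2-\kappa']$, where $\kappa'>0$ is fixed and so small that $|E_j|\le 2-2\kappa'$.

\begin{proposition}\label{p:input}
Let $H$ be a band matrix with profile {\rm(a)} or {\rm(b)} and $g\ge N^\eps$. The law of the $\zeta$'s may depend on $N$, provided that it has mean zero, variance one, and all moments bounded uniformly in $N$. Then, uniformly for $z=E+\ii\eta$ with $E$ in the bulk and $1/N\le\eta\le g/N$,
\begin{equation}\label{e:ll}
|m_N(z)-m(z)|\prec\frac1{N\eta},\qquad\max_a|G_{aa}(z)-m(z)|\prec\frac1{\sqrt{N\eta}} .
\end{equation}
Uniformly over deterministic functions $A$ with $|A|\le1$, supported in an interval of length at most $3W$, and over $\lambda_i,\lambda_l$ in the bulk,
\begin{equation}\label{e:que}
\Big|\sum_aA(a)U_{il}(a)\Big|\prec N^{-1/2}.
\end{equation}
Finally,
\begin{equation}\label{e:rig}
|\lambda_j-E_j|\prec1/W .
\end{equation}
\end{proposition}

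The bounds \eqref{e:ll} and \eqref{e:que} are special cases of the results of \cite[Section 3]{ER}. The first is extended from $\eta\ge N^{-1+\epsilon}$ to $\eta\ge1/N$ by the usual monotonicity argument. The second is quantum unique ergodicity for an observable that lives on one band width. It expresses the two-resolvent bound
\[
\Tr\big(\Im G(z_1)\,\mathring A\,\Im G(z_2)\,\mathring A^*\big)\prec N
\]
for the traceless part $\mathring A$ of $A$, at $\Im z_1=\Im z_2=N^{-1+\epsilon}$. Summing \eqref{e:que} over $N/W$ intervals gives the rate $\sqrt N/W$ for general bounded diagonal observables.

For \eqref{e:rig}, recall from \cite[Theorem 2.3 and Section 7]{EKYY} that $|m_N-m|\prec(W\eta)^{-1}$ away from the points $\pm2$, and that $\|H\|\le3$ with very high probability. The Helffer--Sj\"ostrand formula, applied to a smoothed indicator of $[-5,E]$, then gives \eqref{e:rig}.

It follows from \eqref{e:ll} that $\|u_i\|_\infty^2\prec1/N$ in the bulk, and that a bulk interval of length $1/N$ contains $O_\prec(1)$ eigenvalues. For the GOE and GUE, \eqref{e:ll} and \eqref{e:rig} hold by \cite{EYY}.

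\subsection{The reverse flow}
Let $\mathcal Aq=\frac12(q''+(uq)')$ be the forward generator of the standard Ornstein--Uhlenbeck process. The following lemma is a version of the argument of \cite{EPRSY}.

\begin{lemma}\label{l:rev}
Let $p_v$ be the density of $\sqrt v\,\zeta$, where $\kappa\le v\le\kappa^{-1}$, and let $0<s\le N^{-\eps/3}$. For large $N$ there is a probability density $q\le2p_v$, with mean zero and variance $1+e^s(v-1)$, such that $\|e^{s\mathcal A}q-p_v\|_1\le N^{-3}$.
\end{lemma}

\begin{proof}
Fix an integer $J>10/\eps$ and let $q_s=\sum_{n<J}(-s\mathcal A)^np_v/n!$. Differentiating $e^{s\mathcal A}q_s$ in $s$ gives $\|e^{s\mathcal A}q_s-p_v\|_1\le s^J\|\mathcal A^Jp_v\|_1$. The function $q_s$ has mass one and mean zero. It has the required variance up to $O(s^J)$, because $\int u^2\mathcal A^np_v=(-1)^n(v-1)$ for $n\ge1$.

By \eqref{e:smooth}, $q_s=(1+sr)p_v$, where all moments of $r$ under $p_v$ are bounded. We replace $r$ by $r\one_{|r|\le s^{-1/2}}$. This changes $q_s$ by $O(s^J)$ in $L^1((1+u^2)du)$. We then restore the mass, mean and variance by adding, on $[-1,1]$, a quadratic polynomial with coefficients $O(s^J)$. The result equals $(1+o(1))p_v$ uniformly, and it has all the stated properties.
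\end{proof}

\section{The eigenvalue flow}\label{s:flow}

Let $s_*=T/(N\rho^2)$. Let $H_0$ be the band matrix built from the density $q$ of Lemma \ref{l:rev}, with $v=1$ and $s=s_*$. We obtain $H_s$ by letting its variables $\zeta_{ab},\zeta'_{ab}$ evolve as independent standard Ornstein--Uhlenbeck processes. Then
\begin{equation}\label{e:HT}
\TV(H_{s_*},H)\le1/N,
\end{equation}
and Proposition \ref{p:input} applies to every $H_s$.

Let $D\ge20$ be an absolute constant, to be fixed in Section \ref{s:tv}. To exclude collisions we work with $\widehat H_s=H_s+N^{-D}V_s$, where $V_s$ is an independent stationary GOE or GUE Ornstein--Uhlenbeck process. The process $\widehat H_s$ is a nondegenerate linear diffusion with an absolutely continuous initial law. It therefore almost surely avoids the matrices with a multiple eigenvalue, which form an algebraic set of codimension at least two.

The bounds \eqref{e:ll}--\eqref{e:rig} hold for $\widehat H_s$ simultaneously for all $s\le s_*$. Indeed, they hold for $H_{s'}$ at all points $s'$ of a grid of mesh $N^{-30}$, and with very high probability every $\widehat H_s$ is within $N^{-10}$ of some $H_{s'}$ in norm. This transfers \eqref{e:ll} and \eqref{e:rig}. Moreover, an eigenvector of $\widehat H_s$ with eigenvalue $\lambda$ lies within $N^{-9}$ of the spectral subspace of $H_{s'}$ for $[\lambda-N^{-1},\lambda+N^{-1}]$. This subspace has dimension $O_\prec(1)$, so \eqref{e:que} transfers as well.

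In this section $\lambda_l$ denotes an eigenvalue of $\widehat H_s$, and we relabel the eigenvectors so that $u_i$ belongs to $\lambda_{j+i}$. We introduce the microscopic variables
\[
t=N\rho^2s\in[0,T],\qquad x_i(t)=N\rho\,\big(\lambda_{j+i}(s)-\lambda_j(0)\big).
\]
It\^o's formula and second order perturbation theory give, for $i,l\in I$,
\begin{equation}\label{e:sde}
dx_i=dM_i+\Big(\sum_{l\in I\setminus\{i\}}\frac{1+\alpha_{il}}{x_i-x_l}+f_i\Big)dt,\qquad d\langle M_i,M_l\rangle=\sigma^2(\one_{i=l}+\Delta_{il})\,dt .
\end{equation}
Here the $M_i$ are martingales, and
\[
f_i=\sum_{l\notin I}\frac{1+\alpha_{il}}{x_i-x_l}-\frac{\lambda_{j+i}}{2\rho}.
\]
The coefficients $\alpha_{il}$ and $\Delta_{il}$ are real and symmetric. To write them down, put
\begin{gather*}
\Gamma_{il}=N\sum_{a,b}S_{ab}|u_i(a)|^2|u_l(b)|^2,\qquad
\Gamma'_{il}=N\sum_{a,b}S_{ab}\overline{u_i(a)}u_l(a)\,u_i(b)\overline{u_l(b)},\\
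\Gamma''_{il}=N\sum_aS_{aa}|u_i(a)|^2|u_l(a)|^2 .
\end{gather*}
Up to terms $O(N^{-2D})$ coming from $V_s$, which are negligible below,
\begin{equation}\label{e:coef}
\begin{aligned}
1+\alpha_{il}&=\Gamma_{il},&\one_{i=l}+\Delta_{il}&=\Gamma'_{il}&&(\beta=2),\\
1+\alpha_{il}&=\Gamma_{il}+\Gamma'_{il}-\Gamma''_{il},\qquad&\one_{i=l}+\Delta_{il}&=\Gamma'_{il}-\tfrac12\Gamma''_{il}\qquad&&(\beta=1).
\end{aligned}
\end{equation}
The coefficient $\alpha_{il}$ is only needed for $l\ne i$, and we set $\alpha_{ii}=0$.

\begin{proposition}\label{p:reg}
With probability at least $1-1/N$, the following bounds hold for all $t\le T$:
\begin{align}
|\alpha_{il}|+|\Delta_{il}|&\le\delta/L&&\text{for }i,l\in I,\tag{A1}\\
|x_i-x_0-\gamma_i|&\le\xi&&\text{for }i\in I,\tag{A2}\\
|f_i-F(\gamma_i)|&\le\xi/L&&\text{for }|i|\le L/2.\tag{A3}
\end{align}
\end{proposition}

\begin{proof}
\emph{Proof of {\rm(A1)}.} The profile has a decomposition with $O(N)$ terms,
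\begin{equation}\label{e:fact}
S_{ab}=\frac1W\sum_\nu c_\nu A_\nu(a)A'_\nu(b),\qquad\sum_\nu|c_\nu|\le \frac{CN}W,
\end{equation}
in which $A_\nu$ and $A'_\nu$ are functions of the type allowed in \eqref{e:que}. In case (b) we take indicators of blocks. In case (a) we cut $\Z_N$ into intervals of length between $W$ and $2W$. On each pair of equal or adjacent intervals we expand $\varphi((a-b)/W)$ in a discrete Fourier series of period $8W$. The coefficients have bounded $\ell^1$ norm, because $\varphi$ is smooth.

Since $S$ is doubly stochastic and $\sum_aU_{il}(a)=0$, we have
\[
\Gamma_{il}-1=N\sum_{a,b}S_{ab}U_{ii}(a)U_{ll}(b),\qquad\Gamma'_{il}-\one_{i=l}=N\sum_{a,b}S_{ab}U_{il}(a)U_{li}(b).
\]
By \eqref{e:fact} and \eqref{e:que}, both expressions are $O_\prec(N/W^2)$ for bulk eigenvectors. Delocalization gives $\Gamma''_{il}\prec1/W$. Hence
\begin{equation}\label{e:Gam}
|\Gamma_{il}-1|+|\Gamma'_{il}-\one_{i=l}|+\Gamma''_{il}\prec1/g
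\end{equation}
throughout the bulk. This implies (A1), as $1/g\le\delta^{50}/L$.

\emph{Proof of {\rm(A2)}.} Put $X_l=x_l-x_0$ for all $N$ labels $l$, and let
\[
m_0(w)=\int\frac{\varrho(v)}{v-w}\,dv=\frac1\rho\, m\Big(E_j+\frac w{N\rho}\Big).
\]
We use \eqref{e:ll} at $z=\lambda_j+w/(N\rho)$, together with \eqref{e:rig}. This gives
\begin{equation}\label{e:micro}
\sum_l\frac1{X_l-w}=m_0(w)+O_\prec\Big(\frac1{\Im w}\Big)\qquad\text{for }|w|\le10L,\ \Im w\ge1 .
\end{equation}
Apply the Helffer--Sj\"ostrand formula with a cutoff at height $L$. It shows that every interval $J\subset[-2L,2L]$ contains $\int_J\varrho+O_\prec(1)$ of the points $X_l$. Since $X_0=0$, we obtain $|X_i-\gamma_i|\prec1$ for $i\in I$.

\emph{Proof of {\rm(A3)}.} Fix $|i|\le L/2$ and let $e_b=\sum_aS_{ab}U_{ii}(a)$. Then $\sum_be_b=0$, and $\sum_b|e_b|\prec g^{-1/2}$ by \eqref{e:que}. For $w$ and $z$ as above,
\[
\sum_l\frac{\Gamma_{il}-1}{X_l-w}=\frac1\rho\sum_be_b\,\big(G_{bb}(z)-m(z)\big)\prec\frac1{\sqrt{g\,\Im w}}\le\frac1{\Im w}.
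\]
Therefore \eqref{e:micro} remains true with the weights $\Gamma_{il}$. We subtract the terms with $l\in I$, which we evaluate by \eqref{e:Gam} and $|X_l-\gamma_l|\prec1$. It follows that
\[
\Phi(w):=\sum_{l\notin I}\frac{\Gamma_{il}}{X_l-w}-\int_{\R\setminus[\gamma_{-L},\gamma_L]}\frac{\varrho(v)}{v-w}\,dv
\]
satisfies $\Phi(w)\prec1/|\Im w|$ for $|w|\le10L$ and $|\Im w|\ge1$.

The function $\Phi$ is analytic for $|w|\le0.9L$. In this disc $\Phi'\prec1/L$, because $\Gamma_{il}\ge0$ and hence
\[
\sum_{l\notin I}\frac{\Gamma_{il}}{|X_l-w|^2}\le\frac CL\,\Im\sum_l\frac{\Gamma_{il}}{X_l-\ii L}.
\]
Thus $\Phi(w)\prec(1+|\Im w|)^{-1}$ on the whole circle $|w|=0.8L$, and Cauchy's formula gives $\Phi(X_i)\prec1/L$. Since $\Re m(E)=-E/2$ in the bulk,
\[
\sum_{l\notin I}\frac{\Gamma_{il}}{X_i-X_l}-\frac{\lambda_{j+i}}{2\rho}=F(X_i)+\frac{E_j-\lambda_j}{2\rho}-\Phi(X_i)=F(\gamma_i)+O_\prec(1/L).
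\]
This proves (A3) for $\beta=2$.

For $\beta=1$ we must also bound $\sum_{l\notin I}(|\Gamma'_{il}|+\Gamma''_{il})/|X_i-X_l|$. The bulk eigenvalues contribute $O_\prec(1/g)$, by \eqref{e:Gam}. For the others, $|X_i-X_l|\ge cN$. We have $\sum_l\Gamma''_{il}\le CN/W$. By \eqref{e:fact}, the Cauchy--Schwarz inequality and Parseval's identity,
\[
\sum_l|\Gamma'_{il}|\le\frac NW\sum_\nu|c_\nu|\,\|A_\nu u_i\|\,\|A'_\nu u_i\|\prec\frac NW .
\]
So the eigenvalues outside the bulk contribute $O_\prec(1/W)$.
\end{proof}

Let $\tau_x$ be the first time at which one of (A1)--(A3) fails or $|x_0|\ge\xi^2$. For $t<\tau_x$ we have $|x_i-\gamma_i|\lesssim1$ for all $i\in I$.

\begin{lemma}\label{l:stop}
$\PP(\tau_x\le T)\lesssim\delta$.
\end{lemma}

\begin{proof}
Let $Z=\sum_{i\in I}\int_0^{x_i}\chi_L$. Before $\tau_x$, its drift is
\[
\frac12\sum_{i\ne l}(1+\alpha_{il})\chi_L[x_i,x_l]+\sum_i\chi_L(x_i)f_i+\frac{\sigma^2}2\sum_i(1+\Delta_{ii})\chi_L'(x_i).
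\]
The function $\chi_L[\cdot,\cdot]$ is $O(1/L)$ and has gradient $O(1/L^2)$. Up to an error $\lesssim1$, the drift therefore equals
\[
\frac12\iint\chi_L[u,v]\varrho(u)\varrho(v)\,du\,dv+\int\chi_L(u)F(u)\varrho(u)\,du,
\]
with integrals over $[\gamma_{-L},\gamma_L]$. This vanishes by the definition of $F$. The quadratic variation of $Z$ grows at rate $O(L)$, so
\[
\E|Z(\tau_x\wedge T)-Z(0)|\lesssim T+\sqrt{TL}\lesssim\delta L .
\]
If $|x_0(\tau_x\wedge T)|=\xi^2$, then by (A2) all particles have moved by at least $\xi^2-2\xi$ in the same direction. In that case $Z$ has changed by at least $L$. The lemma follows from Markov's inequality and Proposition \ref{p:reg}.
\end{proof}

Now let $\mu(s)$ be the stationary Dyson Brownian motion, which has the law of the spectrum of $V_s$, and put $z_i(t)=N\rho(\mu_{j+i}(s)-\mu_j(0))$. The process $z$ satisfies \eqref{e:sde} with $\alpha=\Delta=0$ and $M_i=\sigma B_i$, where the $B_i$ are independent Brownian motions. We denote its outer force by $\tilde f_i$ and define $\tau_z$ in the same way as $\tau_x$. Note that $\tau_z$ is a function of the path of $\mu$. The proofs above, with $\Gamma_{il}=1$, give
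\begin{equation}\label{e:tauz}
\PP(\tau_z\le T)\lesssim\delta .
\end{equation}

\section{Steering the Dyson Brownian motion}\label{s:couple}

In this section we prove the following statement. We use only \eqref{e:sde}, (A1)--(A3), Lemma \ref{l:stop} and \eqref{e:tauz}.

\begin{proposition}\label{p:couple}
The process $\widehat H$ can be coupled with a GOE or GUE spectrum $\mu$ so that, outside an event of probability $\lesssim\delta^{1/2}$,
\[
\max_{|i|\le K}\big|x_i(T)-x_0(T)-N\rho(\mu_{j+i}-\mu_j)\big|\le 2N^{-D/3}.
\]
\end{proposition}

Before $\tau_x$, the $I\times I$ matrix $\Delta$ has norm at most $3\delta$. For $t<\tau_x$ we define the Brownian motions $(B_i)_{i\in I}$ by
\[
dB=\sigma^{-1}(1+\Delta)^{-1/2}dM .
\]
After $\tau_x$, and for $i\notin I$, we use independent noise. By L\'evy's characterization, $B$ is a standard Brownian motion in $\R^N$. We use it to drive $\mu$, started from an independent Gaussian spectrum.

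With $\Xi=(1+\Delta)^{1/2}-1$ we have $dM=\sigma(1+\Xi)\,dB$ and $\Xi^2\le\Delta^2$. In particular,
\begin{equation}\label{e:Xi}
\|\Xi\|\le3\delta,\qquad(\Xi^2)_{ii}\le3\delta^2/L .
\end{equation}

From a certain time $t_1$ on, we will add a bounded adapted drift $h_i\,dt$ to $dz_i$. We will also subtract from $z$ a number $v$, known at time $t_1$, with $|v|\lesssim1$. Before $t_1$ we take $h=0$ and $v=0$. We put
\[
y_i=z_i-v,\qquad d_i=y_i-x_i,\qquad\tau=\tau_x\wedge\tau_z,
\]
where $\tau_z$ is the same function of the path as before. For $t<\tau$ we then have
\begin{equation}\label{e:apriori}
|x_i-\gamma_i|+|d_i|\lesssim1\quad(i\in I),\qquad|f_i-\tilde f_i|\lesssim\frac1L,\quad|\tilde f_i|\lesssim\delta+\frac{|i|}L\quad(|i|\le L/2).
\end{equation}
All sums below run over $I$. Our test functions are supported in $[-L/4,L/4]$, so the outer forces only occur for $|i|\le L/2$.

\subsection{A weighted energy inequality}
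For $\psi\ge0$ we define
\[
Q_\psi=\sum_i\int_{x_i}^{y_i}\psi(u)(y_i-u)\,du,\qquad\Psi_i=\int_{x_i}^{y_i}\psi(u)\,du .
\]
The $i$-th term of $Q_\psi$ lies between $0$ and $d_i\Psi_i$. It equals $d_i^2/2$ if $\psi=1$ between $x_i$ and $y_i$. With this form of the weighted energy, the terms that are singular at small gaps have a good sign. For this reason we need no level repulsion estimate for $H$.

\begin{lemma}\label{l:energy}
Let $R\in\{K,L\}$. Let $\psi\ge0$ be supported in $[-L/4,L/4]$ and satisfy $R^n|\psi^{(n)}|\lesssim\omega_R$ for $n=0,1,2$. Denote by $\bar\psi_{il}$ the mean of $\psi$ between $x_i$ and $x_l$. For $t<\tau$, the drift of $Q_\psi$ is at most
\begin{equation}\label{e:energy}
-\frac12\sum_{0<i-l\le R}\frac{\bar\psi_{il}\,(d_i-d_l)^2}{(x_i-x_l)(y_i-y_l)}+\sum_ih_i\Psi_i+\mathcal E,\qquad 0\le\mathcal E\lesssim\frac1R\sum_i\omega_R(i)\,d_i^2+\frac RL .
\end{equation}
In particular, $\mathcal E\lesssim1$.
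\end{lemma}

\begin{proof}
We have $\partial_{y_i}Q_\psi=\Psi_i$ and $\partial_{x_i}Q_\psi=-\psi(x_i)d_i$. Write $r=x_i-x_l$ and $r'=y_i-y_l$, so that $rr'>0$ and $r'-r=d_i-d_l$. The pair $\{i,l\}$ contributes
\begin{equation}\label{e:pair}
\frac{\Psi_i-\Psi_l}{r'}-(1+\alpha_{il})\frac{\psi(x_i)d_i-\psi(x_l)d_l}{r}
\end{equation}
to the drift.

\emph{Near pairs.} Let $|i-l|\le R$. For $\theta\in[0,1]$ put $x^\theta=x_l+\theta r$ and $d^\theta=d_l+\theta(r'-r)$. Then
\begin{align*}
\Psi_i-\Psi_l&=r'\int_0^1\psi(x^\theta+d^\theta)\,d\theta-r\,\bar\psi_{il},\\
\psi(x_i)d_i-\psi(x_l)d_l&=r\int_0^1\psi'(x^\theta)d^\theta\,d\theta+(r'-r)\,\bar\psi_{il}.
\end{align*}
Hence \eqref{e:pair} equals
\[
\int_0^1\big[\psi(x^\theta+d^\theta)-\psi(x^\theta)-(1+\alpha_{il})\psi'(x^\theta)d^\theta\big]\,d\theta-\bar\psi_{il}\Big[q+\alpha_{il}\frac{r'-r}r\Big],\qquad q=\frac{(r'-r)^2}{rr'} .
\]
Since $r'/r\le q+2$, we have
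\[
\Big|\alpha_{il}\frac{r'-r}r\Big|\le\frac q4+\alpha_{il}^2\frac{r'}r\le\frac q2+2\alpha_{il}^2 .
\]
By Taylor's formula, \eqref{e:pair} is therefore at most $-\bar\psi_{il}q/2$, plus a term
\[
\lesssim\omega_R(i)\Big(\frac{d_i^2+d_l^2}{R^2}+\frac1{RL}+\frac1{L^2}\Big).
\]
Here $\omega_R(i)$ and $\omega_R(l)$ are comparable, and $\sum_i\omega_R(i)\le CR$. So the sum of these terms obeys the bound claimed for $\mathcal E$.

\emph{Far pairs.} If $|i-l|>R$, then $|r|$ and $|r'|$ are comparable to $|i-l|$. We write \eqref{e:pair} as $P_{il}+P_{li}$, where
\[
P_{il}=\frac{\Psi_i-\psi(x_i)d_i}{r'}-\frac{\psi(x_i)d_i(d_i-d_l)}{rr'}-\frac{\alpha_{il}\psi(x_i)d_i}r .
\]
This gives
\[
|P_{il}|\lesssim\omega_R(i)\Big(\frac{d_i^2}{R|i-l|}+\frac{d_i^2+d_l^2}{|i-l|^2}+\frac1{L|i-l|}\Big).
\]
The sum again obeys the bound for $\mathcal E$, because $\sum_{i:|i-l|>R}\omega_R(i)|i-l|^{-2}\le C\omega_R(l)/R$.

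\emph{Other terms.} By \eqref{e:apriori}, the outer forces on the $i$-th particles contribute
\[
(\Psi_i-\psi(x_i)d_i)\tilde f_i+\psi(x_i)d_i(\tilde f_i-f_i)\lesssim\omega_R(i)\Big(\frac{d_i^2}R+\frac1L\Big).
\]
The It\^o correction of the $i$-th term is
\[
\frac{\sigma^2}2\Big[\psi(y_i)-\psi(x_i)-\psi'(x_i)d_i+(\Xi^2)_{ii}\,\psi(x_i)-\Delta_{ii}\,\psi'(x_i)d_i\Big].
\]
It satisfies the same bound, by \eqref{e:Xi} and (A1). Summing over $i$ completes the proof.
\end{proof}

The martingale part of $Q_\psi$ has bounded coefficients before $\tau$, and $Q_\psi\ge0$. We may thus integrate \eqref{e:energy} up to $\tau$ and obtain upper bounds for $\E\,Q_\psi(t)\one_{t<\tau}$.

\subsection{Relaxation to a translate}

\begin{lemma}\label{l:relax}
Let $h=0$. There exist a deterministic time $t_1\in[T-2T',T-T']$ and a random variable $v$, measurable at time $t_1$ and with $|v|\lesssim1$, such that
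\begin{equation}\label{e:relax}
\E\,\one_{t_1<\tau}\sum_i\omega_K(i)\,\big(z_i(t_1)-x_i(t_1)-v\big)^2\lesssim\delta^2K .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $y=z$ and $d=z-x$.

\emph{Step 1: a good time.} Apply Lemma \ref{l:energy} with $\psi=\chi_L$ and $R=L$. Since $Q_\psi(0)\lesssim L$ and $\mathcal E\lesssim1$, the first sum in \eqref{e:energy} has expected time integral $\lesssim L$. Moreover, $(x_i-x_l)(y_i-y_l)\lesssim(i-l)^2$. Hence there is $t_1\in[T-2T',T-T']$ with
\begin{equation}\label{e:dir}
\E\,\one_{t_1<\tau}\sum_{\substack{|i|,|l|\le L/9\\ i\ne l}}\frac{(d_i(t_1)-d_l(t_1))^2}{(i-l)^2}\lesssim\frac L{T'}=\delta^{-5}.
\end{equation}

\emph{Step 2: local averages of $d$.} Let $\eta=L^{1/2}$. For $|u|\le T$ and $t\le t_1$, set
\[
\eta_t=\eta+\pi(t_1-t),\qquad w_t=u+\ii\eta_t,\qquad P_t(x)=\frac1\pi\Im\frac1{x-w_t}.
\]
With $\psi=P_t\chi_L$ we define $Y_u(t)=\sum_i\int_{x_i}^{y_i}\psi$. We claim that
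\begin{equation}\label{e:Y}
\E\,|Y_u(t_1\wedge\tau)-Y_u(0)|^2\lesssim\delta^2 .
\end{equation}
Put $x_i^\theta=x_i+\theta d_i$. After symmetrizing the interaction, the drift of $Y_u$ is
\begin{align}
&\sum_id_i\int_0^1\Big(\partial_t\psi(x_i^\theta)+\sum_{l\ne i}\psi[x_i^\theta,x_i^\theta,x_l^\theta]\Big)d\theta+\sum_id_i\int_0^1\Big(\psi'(x_i^\theta)\tilde f_i+\frac{\sigma^2}2\psi''(x_i^\theta)\Big)d\theta\label{e:Y1}\\
&\quad+\sum_i\psi(x_i)(\tilde f_i-f_i)-\frac{\sigma^2}2\sum_i\Delta_{ii}\psi'(x_i)-\frac12\sum_{i\ne l}\alpha_{il}\psi[x_i,x_l].\label{e:Y2}
\end{align}
The difference $P_t-\psi$ has time derivative $O(L^{-2})$, and its $n$-th space derivative is $O(TL^{-2-n})$. In the first sum of \eqref{e:Y1} we may thus replace $\psi$ by $P_t$, at a cost $\lesssim1/L$. The integrand then becomes
\[
\frac1\pi\Im\bigg[\frac1{(x_i^\theta-w_t)^2}\Big(\sum_{l\ne i}\frac1{x_l^\theta-w_t}-\ii\pi\Big)\bigg].
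\]
By \eqref{e:apriori}, the inner bracket is $\lesssim1/\eta+L/N+T/L\lesssim\delta^2$ in absolute value. Also $\sum_i|x_i^\theta-w_t|^{-2}\lesssim1/\eta_t$. So the first sum is $\lesssim\delta^2/\eta_t+1/L$.

For the second sum of \eqref{e:Y1} we use $|\psi'(x)|\le C\eta_t|x-w_t|^{-3}$ and $|\tilde f_i|\lesssim\delta+|x_i^\theta-w_t|/L$. It is $\lesssim\delta/\eta_t+1/L+1/\eta_t^2$. All terms in \eqref{e:Y2} are $\lesssim1/L$, by \eqref{e:apriori}, (A1) and
\[
|\psi[x,x']|\le\frac{C}{|x-w_t||x'-w_t|}+\frac{CT}{L^3}.
\]
Altogether the drift is $\lesssim\delta/\eta_t+1/L$ in absolute value, and its time integral is $\lesssim\delta$.

The martingale part of $Y_u$ has increments
\[
\sigma\sum_i\Big(\psi(y_i)-\psi(x_i)-\sum_l\Xi_{il}\psi(x_l)\Big)dB_i .
\]
By \eqref{e:Xi}, its quadratic variation is $\lesssim\int_0^{t_1}(\eta_t^{-3}+\delta^2\eta_t^{-1})\,dt\lesssim\delta^2$. This proves \eqref{e:Y}.

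At time zero the kernel has width comparable to $T$. Hence $|Y_u(0)-Y_0(0)|\lesssim|u|/T$ on $\{\tau>0\}$. With $v=Y_0(t_1)\one_{t_1<\tau}$ we obtain $|v|\lesssim1$ and
\begin{equation}\label{e:Yv}
\E\,\one_{t_1<\tau}\,(Y_u(t_1)-v)^2\lesssim\delta^2+u^2/T^2 .
\end{equation}

\emph{Step 3: conclusion.} Let $|i|\le T/2$ and $t_1<\tau$. Then $Y_{\gamma_i}(t_1)=\sum_lc_ld_l(t_1)$, where
\[
0\le c_l\le\frac{C\eta}{\eta^2+(i-l)^2},\qquad\Big|\sum_lc_l-1\Big|+\sum_{|l|>L/9}c_l\lesssim\delta^2 .
\]
By the Cauchy--Schwarz inequality, at time $t_1$ we have
\[
(d_i-Y_{\gamma_i})^2\lesssim\eta\sum_{|l|\le L/9,\ l\ne i}\frac{(d_i-d_l)^2}{(i-l)^2}+\delta^2 .
\]
We combine this with \eqref{e:dir} and \eqref{e:Yv}. For $|i|>T/2$ we use only $|d_i-v|\lesssim1$. The left side of \eqref{e:relax} is then $\lesssim\eta\delta^{-5}+\delta^2K+K^2/T$, which is $\lesssim\delta^2K$ by \eqref{e:scales}.
\end{proof}

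\subsection{Proof of Proposition \ref{p:couple}}
From time $t_1$ on we have $y=z-v$, with $t_1$ and $v$ as in Lemma \ref{l:relax}.

\emph{The control.} Let $n=\lceil D\log_2N\rceil$. Choose times $t_1<t_2<\dots<t_{n+1}=T$ with $t_{m+1}-t_m=\ell_m:=2^{-m}\ell$. The number $\ell$ is then comparable to $T'$. For $0\le m\le n$ put $K_m=(3-m/n)K$. Let $0\le\psi_m\le1$ be a smooth cutoff that equals $1$ for $|u|\le K_m$ and vanishes for $|u|\ge K_m+K/(3n)$. Then $\psi_m\le\psi_{m-1}$. Since $n\lesssim1$, we can choose these functions so that Lemma \ref{l:energy} applies to them with $R=K$, uniformly in $m$. For $t\in[t_m,t_{m+1})$ we set
\[
h_i=-\frac2{\ell_m}\,d_i\,\one_{i\in J_m}\one_{t<\tau},\qquad J_m=\Big\{i\in I:|\gamma_i|\le K_m+\frac{2K}{3n}\Big\}.
\]
We have $h_i\Psi_i\le0$ for every weight $\psi\ge0$. By \eqref{e:apriori}, only the indices in $J_m$ contribute to $Q_{\psi_m}$, and for these indices $\psi_{m-1}=1$ between $x_i$ and $y_i$. During the $m$-th stage and before $\tau$, we thus have
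\begin{equation}\label{e:ctrl}
\sum_ih_i\int_{x_i}^{y_i}\psi_m\le-\frac2{\ell_m}Q_{\psi_m},\qquad\sum_ih_i^2\le\frac8{\ell_m^2}Q_{\psi_{m-1}} .
\end{equation}

\emph{The error term stays small.} Apply Lemma \ref{l:energy} with $\psi=\omega_K\chi_L$ and $R=K$, using only $\mathcal E\lesssim1$. Together with \eqref{e:relax}, this gives, for $t_1\le t\le T$,
\[
\E\,\one_{t<\tau}\sum_i\omega_K(i)\,d_i(t)^2\lesssim\delta^2K+T'+\frac{K^2}L\lesssim\delta K .
\]
The term $K^2/L$ accounts for the region where $\chi_L<1$. Consequently there is a number $\delta'\lesssim\delta$ such that $\E\,\mathcal E\one_{t<\tau}\le\delta'$, for all the weights $\psi_m$ and all $t\in[t_1,T]$.

\emph{Decay and cost.} Let $q_m(t)=\E\,Q_{\psi_m}(t)\one_{t<\tau}$. By Lemma \ref{l:energy} and \eqref{e:ctrl},
\begin{align}
q_m(t_{m+1})&\le e^{-2}q_{m-1}(t_m)+\delta'\ell_m,\label{e:rec}\\
q_{m-1}(t)&\le q_{m-1}(t_m)+\delta'\ell_m\qquad\text{for }t_m\le t\le t_{m+1}.\label{e:rec2}
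\end{align}
By \eqref{e:rec}, the ratios $a_m=q_{m-1}(t_m)/\ell_m$ satisfy $a_{m+1}\le2e^{-2}a_m+2\delta'$. By \eqref{e:relax}, $a_1\lesssim\delta^2K/T'=\delta$. Since $2e^{-2}<1$, we get $a_m\lesssim\delta$ uniformly for $m\le n+1$. The case $m=n+1$ gives
\begin{equation}\label{e:end}
\E\,\one_{T<\tau}\sum_{|i|\le K}d_i(T)^2\le2q_n(T)\le N^{1-D}.
\end{equation}
From \eqref{e:ctrl} and \eqref{e:rec2} we obtain the total cost,
\begin{equation}\label{e:cost}
\E\int_{t_1}^T\sum_ih_i^2\,dt\le8\sum_{m=1}^n(a_m+\delta')\lesssim\delta .
\end{equation}

\emph{Change of measure.} The drift $h$ is bounded by a deterministic constant. Girsanov's theorem therefore provides a measure $\QQ$, equivalent to $\PP$ and equal to it at time zero, under which $B+\sigma^{-1}\int h\,dt$ is a Brownian motion. Under $\QQ$, the controlled process $\mu$ is a stationary Dyson Brownian motion. This also shows that the controlled equation, which has a unique solution up to its first collision, has no collisions.

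The relative entropy of $\PP$ with respect to $\QQ$ is $(2\sigma^2)^{-1}\E\int|h|^2dt$. By \eqref{e:cost} and Pinsker's inequality, $\TV(\PP,\QQ)\lesssim\delta^{1/2}$. The bound \eqref{e:tauz} holds under $\QQ$, and Lemma \ref{l:stop} holds under $\PP$. Hence $\PP(\tau\le T)\lesssim\delta^{1/2}$.

By \eqref{e:end} and Markov's inequality, $\max_{|i|\le K}|d_i(T)|\le N^{-D/3}$ outside an event of probability $\lesssim\delta^{1/2}$. The shift $v$ cancels in $d_i-d_0$. Finally, the law of $\mu(s_*)$ under $\PP$ is within $\TV(\PP,\QQ)$ of the Gaussian one. By a maximal coupling we may replace $\mu(s_*)$ by an exact Gaussian spectrum. \qed

\section{Convergence in total variation: Proof of Theorem \ref{t:band}}\label{s:tv}

By \eqref{e:HT} we may replace $H$ by $H_{s_*}$, whose eigenvalues we now denote by $\lambda_i$. Let $\Lambda$ and $\Lambda'$ be the two vectors in \eqref{e:main}. Since $\|\widehat H_{s_*}-H_{s_*}\|\prec N^{-D}$, Proposition \ref{p:couple} gives a coupling in which
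\begin{equation}\label{e:close}
\max_{-1\le i\le k+1}\big|(\lambda_{j+i}-\lambda_j)-(\mu_{j+i}-\mu_j)\big|\le N^{-D/3}
\end{equation}
outside an event of probability $\lesssim\delta^{1/2}$. In Lemma \ref{l:bv} below we show that, for all $r\in\R^k$,
\begin{equation}\label{e:bv}
\TV(\Lambda,\Lambda+r)+\TV(\Lambda',\Lambda'+r)\lesssim\delta^{1/2}+N^{C_0}|r|_\infty ,
\end{equation}
where $C_0$ is an absolute constant that does not depend on $D$.

Let $O:\R^k\to[0,1]$ be measurable. Let $\tilde O$ be its convolution with the uniform law on a centered cube of side $N^{-C_0-1}$. By \eqref{e:bv}, replacing $O$ by $\tilde O$ changes $\E\,O(\Lambda)$ and $\E\,O(\Lambda')$ by $\lesssim\delta^{1/2}$. The function $\tilde O$ is $N^{C_0+2}$-Lipschitz for the maximum norm. We fix $D=3C_0+20$. Then \eqref{e:close} gives $|\E\,\tilde O(\Lambda)-\E\,\tilde O(\Lambda')|\lesssim\delta^{1/2}$. Therefore $\TV(\Lambda,\Lambda')\lesssim\delta^{1/2}$, which proves Theorem \ref{t:band} with $c=\eps/400$.

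\begin{lemma}\label{l:bv}
The bound \eqref{e:bv} holds.
\end{lemma}

\begin{proof}
The ordered Gaussian eigenvalues have a density proportional to $\prod_{i<l}(\mu_l-\mu_i)^\beta e^{-\beta N\sum\mu_i^2/4}$. Integration by parts in the direction $(1,2,\dots,N)$ gives
\begin{equation}\label{e:gap}
\E\sum_{i<l}\frac{l-i}{\mu_l-\mu_i}=\frac N2\,\E\sum_ii\mu_i\le CN^3 .
\end{equation}
So all their gaps exceed $3N^{-4}$ with probability $1-O(1/N)$.

For the matrix $H_{s_*}$, let $\mathfrak g$ be the smallest gap among $\lambda_{j-1},\dots,\lambda_{j+k+1}$. Let $\Delta^{(k)}=(\Delta_{il})_{0\le i,l\le k}$ be given by \eqref{e:coef}. Let $0\le\Theta\le1$ be a product of Lipschitz cutoffs in $N^4\mathfrak g$ and in the Hilbert--Schmidt norm $\|\Delta^{(k)}\|_2$, such that
\[
\Theta=1\ \text{ if }\ \mathfrak g\ge2N^{-4}\text{ and }\|\Delta^{(k)}\|_2\le\tfrac14,\qquad\Theta=0\ \text{ if }\ \mathfrak g\le N^{-4}\text{ or }\|\Delta^{(k)}\|_2\ge\tfrac12 .
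\]
By \eqref{e:close}, \eqref{e:gap} and \eqref{e:Gam}, which also holds for $H_{s_*}$, we have $\E(1-\Theta)\lesssim\delta^{1/2}$.

Given $H_0$, the matrix $H_{s_*}$ is an affine function of a standard Gaussian vector $\mathbf w$ of dimension at most $N^2$. The gradients $\nabla_{\mathbf w}\lambda_{j+i}$, $0\le i\le k$, have the Gram matrix
\[
\mathcal G=(1-e^{-s_*})\,\frac{\sigma^2}N\,(1+\Delta^{(k)}).
\]
On the support of $\Theta$ we have $\|\mathcal G^{-1}\|\le CN^2$, and the second derivatives of these eigenvalues are $O(N^4)$. The vector fields
\[
\mathbf v_i=\sum_{l=0}^k(\mathcal G^{-1})_{il}\nabla_{\mathbf w}\lambda_{j+l},\qquad1\le i\le k,
\]
satisfy $\mathbf v_i\cdot\nabla_{\mathbf w}\Lambda_l=\one_{i=l}$. Moreover, $\Theta\mathbf v_i$ and its divergence are bounded by a fixed power of $N$. For smooth bounded $O$, Gaussian integration by parts gives
\[
\big|\E\,\Theta\,(\partial_iO)(\Lambda)\big|=\big|\E\,O(\Lambda)\big(\Theta\,\mathbf v_i\cdot\mathbf w-\operatorname{div}(\Theta\mathbf v_i)\big)\big|\le N^{C_0-1}\|O\|_\infty .
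\]
We apply this to translates of $O$, sum over $i$ and integrate along the segment from $0$ to $r$. This yields $|\E\,\Theta\,(O(\Lambda+r)-O(\Lambda))|\le N^{C_0}|r|_\infty\|O\|_\infty$, which proves the bound for $\Lambda$. The same argument applies to the GOE or GUE matrix, for which $\mathcal G=\sigma^2/N$.
\end{proof}

\section{The hard edge: Proof of Theorem \ref{t:hard}}\label{s:hard}

We run the same argument for the $2N\times2N$ matrix
\[
H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},
\]
whose eigenvalues are the singular values of $X$ and their negatives. We label them by half-integers, so that $\lambda_{-i}=-\lambda_i$. In the rescaling we replace $N$ by $2N$ and $E_j$ by $0$, so that $\rho=1/\pi$ and $x_i=2N\rho\lambda_i$. We let $L$ be a half-integer nearest to $N^{1-\eps/2}$, and $I=\{i\in\Z+\frac12:|i|\le L\}$. The other scales are as in \eqref{e:scales}.

\emph{The flow.} We apply Lemma \ref{l:rev} to each entry, with $v=NS_{ab}$. This gives a matrix $X_0$ such that the flow $dX_s=-\frac12X_s\,ds+N^{-1/2}d\mathcal B_s$ satisfies $\TV(X_{s_*},X)\le2/N$. Here $\mathcal B$ is a matrix of independent standard real or complex Brownian motions. The variance profile of $X_s$ is $N^{-1}+e^{s_*-s}(S_{ab}-N^{-1})$, which is again flat and doubly stochastic.

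For such profiles, Ajanki, Erd\H os and Kr\"uger \cite{AEK} proved that the first bound in \eqref{e:ll} holds for $|z|\le10$, including $E=0$. This is their extension of the hard edge law of \cite{CMS}. The proofs of (A2) and (A3) with $\Gamma_{il}=1$ use nothing else, since by symmetry the origin takes the place of $x_0$. Thus, with probability at least $1-1/N$, we have $|x_i-\gamma_i|\le\xi$ for $i\in I$, as well as (A3), for all $t\le T$. The same holds for the stationary Gaussian process $z$. Lemma \ref{l:stop} is not needed.

If $\beta=1$, we multiply $\lambda_{\pm1/2}$ by the sign of $\det X_s$, which removes their reflection at the origin. Both $x$ and $z$ then satisfy \eqref{e:sde} with $\alpha=0$ and $M_i=\sigma B_i$, with two modifications:
\begin{itemize}
\item[(i)] $B_{-i}=-B_i$, and the $B_i$ with $i>0$ are independent;
\item[(ii)] if $\beta=1$, the particles $i$ and $-i$ do not interact.
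\end{itemize}
Interacting particles never collide. We drive $x$ and $z$ by the same $B$, so that $\Xi=0$.

\emph{The coupling.} Lemma \ref{l:energy} was proved pair by pair, and its It\^o correction involves only the brackets of $x_i$ and $y_i$ with the same index. It therefore remains true, with the non-interacting pairs omitted from \eqref{e:energy}.

In Step 2 of Lemma \ref{l:relax}, modification (i) at most doubles the quadratic variation. Modification (ii) changes $\sum_l(x_l^\theta-w_t)^{-1}$ by at most $1/\eta$. In Step 3, the index $l=-i$ has weight $c_l\le C/\eta\le\delta^2$ and can be moved to the error term. Hence \eqref{e:relax} holds. Since $d_{-i}=-d_i$ and the kernel defining $Y_0$ is even, we now have $v=0$.

The control is odd in $i$, so it is realized by shifting the independent Brownian motions $B_i$ with $i>0$. The proof of Proposition \ref{p:couple} is otherwise unchanged. It couples the $\lfloor K\rfloor$ smallest singular values of $X_{s_*}$ with those of a Gaussian matrix to within $N^{-D/3}$, outside an event of probability $\lesssim\delta^{1/2}$.

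\emph{Total variation.} In Section \ref{s:tv}, we let $\Lambda$ and $\Lambda'$ consist of the $k=\lfloor N^{1-\eps}\rfloor$ smallest singular values. We let $\mathfrak g$ be the smallest gap among $0$ and the first $k+1$ singular values. The Gram matrix of the gradients is now the multiple $(1-e^{-s_*})/(\beta N)$ of the identity.

It remains to bound $\mathfrak g$ from below in the Gaussian case. There the ordered singular values $\nu_1<\dots<\nu_N$ have a density proportional to
\[
\prod_{i<l}(\nu_l^2-\nu_i^2)^\beta\prod_i\nu_i^{\beta-1}e^{-\beta N\nu_i^2/2}.
\]
Integration by parts in the direction $(0,1,\dots,N-1)$ gives $\E\sum_i(\nu_{i+1}-\nu_i)^{-1}\le CN^3$, as in \eqref{e:gap}. Moreover, $\PP(\nu_1\le3N^{-4})\le CN^{-3}$ by \cite{Ed}. Lemma \ref{l:bv} and the argument preceding it now apply and give $\TV(\Lambda,\Lambda')\lesssim\delta^{1/2}$. This proves Theorem \ref{t:hard}.

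\end{document}
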